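\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{df}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\E{\mathcal{E}}
\def\W{\mathcal{W}}
\def\ZZ{\mathcal{Z}}
\def\KK{\mathcal{K}}
\def\GG{\mathcal{G}}
\def\OO{\mathcal{O}}
\def\Arc{\mathcal{A}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\C{\mathbf{C}}
\def\q{\mathbf{q}}
\def\e{\mathbf{e}}
\def\Gm{\mathbf{G}_m}
\def\GL{\mathrm{GL}}
\def\Hom{\mathrm{Hom}}
\def\Symb{\mathrm{Symb}}
\def\eps{\epsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{The Eigencurve is Proper along Arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\E$ be the $p$-adic eigencurve of tame level $N$, with weight map $\pi:\E\to\W$ and $U_p$-eigenvalue $\lambda$. Coleman and Mazur~\cite{CM} asked whether the slope $v(\lambda)$ of a family of eigenforms over a punctured disk can become infinite at the puncture. Buzzard and Calegari~\cite{BC} showed that it cannot when $p=2$ and $N=1$. Calegari~\cite{Cal} treated all $p$ and $N$ when the limiting weight is \emph{integral}, that is, equal to $\chi^k\psi$ with $\chi$ cyclotomic, $k\in\Z$, and $\psi$ of conductor dividing $N$. Diao and Liu~\cite{DL} removed the restriction on the weight, and Ye~\cite{Ye} gave a second proof. Hattori and Newton~\cite{HN} deduced that components of finite degree over $\W$ are finite, and there are Hilbert modular analogues~\cite{Hat,Zhu}.

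A punctured disk, however, only detects a degeneration which has finite degree over weight space, and $\pi$ has infinite degree. Consider the Fredholm curve
$$1+w\,\theta(T)=0,\qquad \theta(T)=\sum_{n\ge1}p^{n^2}T^n,\qquad |w|<1.$$
Every map to it from a punctured disk extends: $1/T$ is bounded, and it cannot vanish at the puncture because $\theta$ has arbitrarily large zeros. Yet all of its slopes tend to infinity as $w\to0$. A test which detects this is the \emph{arcwise valuative criterion}, introduced by Achinger, Lara and Youcis~\cite{ALY} in their study of coverings of rigid spaces. We prove that the eigencurve satisfies it.

We regard all spaces as Berkovich spaces over $\C_p$. An \emph{arc} is a continuous injection of $[0,1]$.

\begin{theorem}\label{theorem:main}
Let $p$ be any prime and $N$ any tame level. Let $\gamma:[0,1]\to\W$ be an arc, and let $f:[0,1)\to\E$ be a continuous lift of $\gamma$. Then $f$ extends to a continuous lift $\widetilde f$ on $[0,1]$:
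$$\xymatrix@=4em{ {[0,1)} \ar[r]^{f}\ar[d] & \E\ar[d]^{\pi}\\ {[0,1]}\ar[r]_{\gamma}\ar[ru]_{\widetilde f} & \W}$$
\end{theorem}

We obtain this from an estimate for the slope along the lift. Normalize $v(p)=1$, and let $\q=p$ for odd $p$ and $\q=4$ for $p=2$. Each component of $\W$ is an open disk with coordinate $w=\kappa(1+\q)-1$. The closure $\ZZ$ of its integral weights is a coset of $p\Z_p$, or of $8\Z_2$ if $p=2$. Let $dz$ be the Haar probability measure on $\ZZ$, and put
$$g(\xi)=\frac{p-1}{\q}\int_{\ZZ}v\big((w-z)(\xi)\big)\,dz,\qquad \nu(x)=\frac{v(\lambda(x))}{g(\pi(x))}.$$
The function $g:\W\to(0,1]$ is continuous and equals $1$ on $\ZZ$, so at an integral weight $\nu$ is the slope itself. Call $\xi$ \emph{non-Liouville} if $v((w-w(\chi^k\psi))(\xi))=O(\log k)$ as $k\to+\infty$, for $\chi^k\psi$ in the component of $\xi$. Integral weights are non-Liouville, as are all points outside $\ZZ$.

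\begin{theorem}\label{theorem:bound}
Let $x,y\in\E$ be the ends of a lift of an arc in $\W$.
\begin{enumerate}
\item We have $\nu(y)\le p^2\nu(x)+O(\log(2+\nu(x)))$, with a constant depending only on $p$ and $N$.
\item If $\pi(x)$ and $\pi(y)$ are non-Liouville, then
$$\nu(y)=\nu(x)+O(\log(2+\nu(x))),$$
with a constant depending only on $p$, $N$ and these two weights.
\end{enumerate}
\end{theorem}

The logarithm in the second part is best possible, already for $p=2$, $N=1$ and arcs ending at weight $0$; see the end of Section~\ref{section:arcs}. We do not know the best constant to put in place of $p^2$ in the first part.

\begin{cor}\label{cor:onto}
Let $\Omega\subset\W$ be a connected open or affinoid subdomain, and let $Y$ be an irreducible component of $\pi^{-1}(\Omega)$. For $x\in Y$, every arc in $\Omega$ starting at $\pi(x)$ lifts to an arc in $Y$ starting at $x$. In particular, $\pi(Y)=\Omega$.
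\end{cor}

Near the boundary of $\W$, Theorem~\ref{theorem:main} follows from the halo theorem of Liu, Wan and Xiao~\cite{LWX}, as extended in~\cite{RZ}. In Section~\ref{section:newton} we adapt their two steps, an estimate in the Mahler basis and Atkin--Lehner duality, to reach any point outside $\ZZ$. The substance of our theorems concerns arcs which run into $\ZZ$, the closure of the weights considered in~\cite{Cal}. Along such an arc we construct a continuous function, of any approximate size $m$, which is nowhere a slope. To do so we rescale the characteristic series of $U_p$ near slope $m$, and let $m$ tend to $0$ $p$-adically. Usually the limit is independent of the weight. Near certain integers, $p$-new forms give it a singularity, and we show instead that a norm of the limit is constant on each member of a pencil of conics.

The rescaling uses the multiplicities of the ghost series of Bergdall and Pollack~\cite{BP}. The corank argument of Lemma~\ref{lemma:corank} is that of Liu, Truong, Xiao and Zhao~\cite{LTXZ}, who determine all slopes for $p\ge11$ when the residual representation is irreducible, and is reducible and very generic at $p$ (see also~\cite{Wang}). We do not determine the slopes, and we need no hypothesis on $p$ or on the residual representation.

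\section{Overconvergent Modular Symbols}

We use the following standard facts~\cite{Buz,Col,CM}. The space $\E$ has pure dimension one, the fibres of $\pi$ are discrete, $|\lambda|\le1$, and $(\pi,\lambda):\E\to\W\times\Gm$ is finite. Classical eigenforms of level $\Gamma_1(N)\cap\Gamma_0(p)$, weight $k>2$ and slope less than $k-1$ are Zariski dense.

Fix a character $\psi$ modulo $N$. We identify a character $\kappa$ of $\Z_p^\times$ satisfying $\kappa(-1)=\psi(-1)$ with the weight $\chi^2\kappa\psi$; there are no eigenforms of the other parity. We shall compute slopes with partial modular symbols (cf.~\cite{BD}), because they come from a free module.

Choose a prime $p'\equiv-1\bmod 24p$. Let $\GG\subset\GL_2(\Z[1/p])$ consist of the matrices $\mat abcd$ of positive determinant with $Np'\mid c$. Its image $\overline\GG$ in $\mathrm{PGL}_2(\Q)$ is torsion free. Indeed, a non-scalar matrix of finite projective order has discriminant $-j\det$ with $1\le j\le4$. This is not a square modulo $p'$, whereas $\GG$ is triangular modulo $p'$. Let $\Delta$ be the $\overline\GG$-module of degree zero divisors on the set of points of $\mathbf P^1(\Q)$ which reduce to $\infty$ modulo $p'$.

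\begin{lemma}\label{lemma:free}
If $\Gamma\subset\overline\GG$ is commensurable with $\mathrm{PSL}_2(\Z)$, then $\Delta$ is free of finite rank over $\Z[\Gamma]$.
\end{lemma}

\begin{proof}
Our cusps give some, but not all, of the boundary circles of the Borel--Serre surface of $\Gamma$. The surface therefore deformation retracts onto the union of these circles and finitely many arcs attached to them. In the universal cover, $\Delta$ is the first homology group relative to the preimage of these circles. It is freely generated by the lifts of the arcs.
\end{proof}

Choose $\zeta$ with $\zeta^2=\psi(p)$, and let $\OO=\Z_p[\psi,\zeta]$. Let $u=\mat abcd\in\GG$ act on the right on $\Delta\otimes\OO$ by $\psi(d)\zeta^{-v(\det u)}u^{-1}$, and put
$$P=(\Delta\otimes\OO)\otimes_{\OO[\GG]}\OO[\GL_2(\Q_p)].$$
The scalars $p$ and $-1$ act on $P$ by $1$ and $\psi(-1)$, and ``free'' will mean free subject to these relations. Let $K=\GL_2(\Z_p)$, let $I\subset K$ be the Iwahori subgroup, and let $\Pi=\mat01p0$. Since $\GL_2(\Q_p)=\GG I$, Lemma~\ref{lemma:free} shows that $P$ is free over $K$, of some rank $h>0$, and is also free over $\langle I,\Pi\rangle$. Hence $P$ has an $I$-basis $\e$, of even cardinality
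$$t=(p+1)h,$$
on which $\Pi$ acts as an involution without fixed points.

For a function $f$ on $\Z_p$ and $u=\mat abcd\in M_2(\Z_p)$ with $p\mid c$ and $p\nmid d$, let
$$(f|u)(z)=\kappa(cz+d)\,f\Big(\frac{az+b}{cz+d}\Big).$$
If $V$ is a space of functions stable under this action, let $\Symb(V)=\Hom_I(P,V)$. Evaluation on $\e$ identifies this with $V^t$. Write $(\phi\|u)(x)=\phi(xu^{-1})|u$, and define
$$U\phi=\sum_{j=0}^{p-1}\phi\|u_j\Pi,\qquad u_j=\mat011j .$$
This is the operator of the double coset $I\mat p001I$. On $V^t$ it is a matrix whose entries are $\OO$-linear combinations of operators $f\mapsto f|u$ with $p\mid a$ and $p\mid c$.

Take $V$ to consist of the functions which are analytic on each coset of $p^n\Z_p$, with $n$ large enough for $\kappa$. Then $U$ is compact, has norm at most $1$, and improves analyticity. As in~\cite{Buz}, the series
$$F(\kappa,T)=\det(1-TU)=\sum_{i\ge0} c_i(\kappa)T^i$$
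does not depend on $n$, and the $c_i$ are analytic functions of $\kappa$ with $|c_i|\le1$. The \emph{slopes of $F$} at a point $\xi$ are those of the Newton polygon of $F(\xi,T)$.

\begin{lemma}\label{lemma:slopes}
If $x\in\E$ has tame character $\psi$, then $v(\lambda(x))$ is either zero or a slope of $F$ at $\pi(x)$.
\end{lemma}

\begin{proof}
Let $V_l$ be the space of polynomials of degree at most $l$, in weight $\kappa=z^l$. It is a representation of $\GL_2(\Q_p)$, and $\Symb(V_l)=\Hom_{\Gamma_0(Np'p)}(\Delta\otimes\OO,V_l)$. A cuspidal eigenform $f$ of weight $l+2$, level $\Gamma_0(Np)$ and character $\psi$ gives the complex symbol $D\mapsto\int_Df(\tau)(\tau-z)^l\,d\tau$. This is nonzero, since it determines the Eichler--Shimura cocycle of $f$. The double coset of $\mat100p$ acts on it by $\lambda/\zeta$, and this operator is conjugate to $U$ by $\Pi$. On the other hand, an Eisenstein series of this level and of slope less than $l+1$ has $\lambda^{\varphi(N)}=1$. By Zariski density, $(\lambda^{\varphi(N)}-1)F(\kappa,\zeta/\lambda)$ vanishes at every point.
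\end{proof}

Near a weight $z^l$ we may take $V$ to be the Tate algebra in $z$. The monomials $z^i$ then give a basis of $\Symb(V)$ indexed by the pairs $(e,i)\in\e\times\Z_{\ge0}$, and we call $i$ the \emph{degree} of $(e,i)$. For a finite set $S$ of indices, let $U_S$ be the corresponding principal minor of $U$. Thus $c_n=(-1)^n\sum_{\#S=n}U_S$. Put
$$d_l=h(l+1).$$

\begin{lemma}\label{lemma:corank}
Let $l\ge0$ satisfy $(-1)^l=\psi(-1)$. Let $S_l$ be the part of $S$ of degree at most $l$, and let $\iota(e,i)=(e\Pi,l-i)$.
\begin{enumerate}
\item $U_S$ vanishes at $z^l$ to order at least $\#(S_l\smallsetminus\iota S_l)-d_l$.
\item $F$ vanishes to order at least $(p-1)d_l/2$ at both points $(z^l,\pm p^{-l/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In weight $z^l$, the indices of degree at most $l$ span the $U$-stable subspace $\Symb(V_l)$, of dimension $(p+1)d_l$. On it, $W\phi=\phi\|\Pi$ is a monomial matrix with underlying permutation $\iota$, and $W^2=p^l$. Since $1$ and the $u_j$ represent $I\backslash K$, we have $U+W=W\circ\mathrm{Tr}$, where $\mathrm{Tr}$ takes values in $\Hom_K(P,V_l)$. So $U+W$ has rank at most $d_l$.

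It follows that the submatrix of $U$ indexed by $S_l$ has rank at most $d_l+\#(S_l\cap\iota S_l)$. Its kernel lies in that of the submatrix indexed by $S$. Likewise, each eigenspace of $W$ has dimension $(p+1)d_l/2$, so $U\mp p^{l/2}$ has a kernel of dimension at least $(p-1)d_l/2$. Now a determinant vanishes at a point to order at least the corank there. For the second claim, apply this to the finite truncations of $1-TU$ and pass to the limit.
\end{proof}

\section{Newton Polygons}\label{section:newton}

Fix a component $\W_0$ of weight space, and let $\KK$ be the set of $l\in\Z$ with $z^l\in\W_0$. This is a residue class modulo $\varphi(\q)$, and is dense in $\ZZ$. Near $\ZZ$ we use the coordinate $k=\log\kappa(1+\q)/\log(1+\q)$. For an integer $r\ge2$, a \emph{disk of depth $r$} is a disk $v(k-l)\ge r$ about some $l\in\KK$. Let $\ZZ_r$ be the union of these finitely many disks, and let $\W_r=\W_0\smallsetminus\ZZ_r$.

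The definition of $g$ gives $g=1-p^{-r-1}$ at the Gauss point of each disk of depth $r$. On $\W_r$, the function $g$ is a constant multiple of the valuation of a polynomial in $w$ with one zero in each such disk. In particular it is harmonic there.

Put
$$\beta(n)=v(\lfloor n/p^r\rfloor!)=\sum_{i=1}^n\max(v(i)-r,0),$$
and let $H_r(n)$ be the sum of the first $n$ terms of the sequence $i-\lfloor i/p^{r+1}\rfloor$, $i\ge0$, with each term repeated $t$ times. If $m>0$ is divisible by $p^{r+1}$ and $j\ge-tm$, then direct summation gives
\begin{equation}\label{eq:H}
H_r(tm+j)=(1-p^{-r-1})(tm^2/2+mj)+H_r(|j|).
\end{equation}

\begin{lemma}\label{lemma:hodge}
On $\ZZ_r$ we have $v(c_n)\ge H_r(n)$ and
$$v(U_S)\ge\sum_{(e,i)\in S}(i-\beta(i))+\sum_{(e,i)\in S'}\beta(\lfloor i/p\rfloor),$$
where $S'$ consists of $\#S$ indices of the smallest possible degrees.
\end{lemma}

\begin{proof}
Put $y=pz$, and let $\mathcal L$ be the set of series $\sum a_ny^n$ with $v(a_n)\ge-\beta(n)$. This is a ring, because $\beta$ is superadditive. Let $u=\mat abcd$ with $p\mid a$, $p\mid c$ and $p\nmid d$. On $\ZZ_r$ we have $v(k(k-1)\cdots(k-n+1))\ge\sum_{i=1}^r\lfloor n/p^i\rfloor$, and so $v\binom kn\ge-\beta(n)$. Hence $\kappa(cz+d)=\kappa(d)(1+cz/d)^k$ lies in $\mathcal L$. Moreover $(az+b)/(cz+d)=b/d+Y$ with $Y\in y\Z_p[[y]]$.

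Let $(z)_j=z(z-1)\cdots(z-j+1)$ and $J=\lfloor j/p\rfloor$. In $\Z_p[Y]$, the polynomial $(b/d+Y)_j$ is divisible by $p^J(\alpha+Y/p)_J$ for some $\alpha\in\Z_p$. The coefficient of $Y^n$ in the latter is $J!/n!$ times the coefficient of $X^J$ in
$$(1+pX)^\alpha\big(p^{-1}\log(1+pX)\big)^n\in\Z_p[[X]].$$
Since $v(J!/n!)\ge\beta(J)-\beta(n)$ for $n\le J$, we find that
\begin{equation}\label{eq:column}
(z)_j|u\in p^{\beta(\lfloor j/p\rfloor)}\mathcal L .
\end{equation}
The monomials are integral combinations of the $(z)_j$. The bound for $U_S$ therefore follows from~\eqref{eq:column} and the Cauchy--Binet formula.

Next, the identity $e^{yX}=\sum_i\binom zi(e^{pX}-1)^i$ shows that the coefficient of $(z)_i$ in $y^n$ is divisible by $p^in!/i!$. So in the orthonormal basis given by the $(z)_i$, an entry of $U$ with row degree $i$ and column degree $j$ has valuation at least $i-\beta(i)+\beta(\lfloor j/p\rfloor)$. Since $\beta(i)-\beta(\lfloor i/p\rfloor)=\lfloor i/p^{r+1}\rfloor$, every principal minor of size $n$ in this basis has valuation at least $H_r(n)$.
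\end{proof}

\begin{lemma}\label{lemma:AL}
Let $\omega$ have conductor $p\q$, and let $\kappa=z^l\omega$ with $l\ge0$. Let $V$ be the space of functions which are polynomial of degree at most $l$ on each coset of $\q\Z_p$, and let $\delta(\omega)$ be the valuation of the determinant of $U$ on $\Symb(V)$. Then $\delta(\omega)+\delta(\omega^{-1})=t\q(l+1)^2$.
\end{lemma}

\begin{proof}
The space $V$ has an $I$-stable lattice, so we may compute $\delta(\omega)$ using different $I$-bases of $P$ on the source and target. On the source use the elements $xu$, where $x$ runs over a $K$-basis and $u$ over $K/I$. On the target use the elements $xu\Pi$. Since
$$(U\phi)(xu\Pi)=\sum_j\phi(xuu_j^{-1})|u_j\Pi,$$
the matrix is then a direct sum of $h$ copies of a single matrix $B_{l,\omega}$.

To describe it, regard $f\in V$ as the homogeneous function $\kappa(z_2)f(z_1/z_2)$ of a column vector with $z_2\in\Z_p^\times$. Then $\phi(xu)\circ u^{-1}$ is a homogeneous function $f_\alpha$ on the primitive vectors which do not reduce to $\alpha=u\infty\in\mathbf P^1(\mathbf F_p)$. Extend it by zero. The displayed formula says that $B_{l,\omega}$ sends $(f_\alpha)$ to $\sum f_\alpha$, written on the $p+1$ residue disks in the coordinates given by the $u\Pi$.

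Suppose first that $l=0$, and regard $B_{0,\omega}$ as a complex matrix, using the values of functions on $\Z/\q$ as coordinates. For the $K$-invariant measure on $\mathbf P^1(\Q_p)$, distinct $f_\alpha$ are orthogonal. To see this, we may take the two points to be $\infty$ and $0$. The inner product is then an integral over $\Z_p^\times$ of $\overline\omega$ times a function invariant under $1+\q\Z_p$, and so it vanishes. Each $f_\alpha$ is spread over $p$ residue disks, and therefore $B_{0,\omega}^*B_{0,\omega}=p$. It follows that $\det B_{0,\omega}\cdot\det B_{0,\omega^{-1}}=p^{(p+1)\q}$.

In general $B_{l,\omega}$ is $B_{0,\omega}\otimes1_{V_l}$, up to the action on $V_l$ of the matrices $u$ and $u\Pi$. The determinant of $\Pi$ on $V_l$ has valuation $l(l+1)/2$. Hence
$$\delta(\omega)+\delta(\omega^{-1})=h(p+1)\q\big((l+1)+l(l+1)\big).\qedhere$$
\end{proof}

\begin{lemma}\label{lemma:touch}
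Let $m>0$ be divisible by $p^{r+1}$. On $\W_r$ we have
$$v(c_{tm+j})\ge g\cdot(tm^2/2+mj).$$
For each $j$, equality holds either everywhere or nowhere. It holds for some $j$, and any such $j$ satisfies $|j|\le t$.
\end{lemma}

\begin{proof}
If $c_n\ne0$, the function $v(c_n)-gH_r(n)/(1-p^{-r-1})$ is superharmonic on the connected open set $\W_r$. Its boundary values are non-negative. At the disks of depth $r$ this is Lemma~\ref{lemma:hodge}, and at the outer boundary it holds because $|c_n|\le1$ and $g\to0$. By the maximum principle~\cite[Chapter 8]{BR}, the function is either positive or identically zero. In view of~\eqref{eq:H}, it only remains to find one case of equality.

Write $m=\q(l+1)$, and choose $\omega$ of conductor $p\q$ with $z^l\omega\in\W_0$. Both weights $z^l\omega^{\pm1}$ have $g=1/\q$, and each lies outside the set $\ZZ_r$ of its own component. By what we have proved, both Newton polygons have height at least $tm^2/(2\q)$ at $tm$. The spaces in Lemma~\ref{lemma:AL} have dimension $tm$, so the two heights add up to at most $tm^2/\q$. Thus the polygon at $z^l\omega$ meets the line $g\cdot(tm^2/2+mj)$, and some coefficient lies on this line.
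\end{proof}

\begin{cor}\label{cor:outside}
On any connected subset of $\pi^{-1}(\W_r)$, the function $\nu$ varies by at most $p^{r+1}$.
\end{cor}

\begin{proof}
Let $m$ be as in Lemma~\ref{lemma:touch}, and let $n=tm+j$ be the largest index giving equality. Throughout $\W_r$, exactly $n$ slopes of $F$ are at most $mg$. The next slope varies continuously with the weight. By Lemma~\ref{lemma:slopes}, the closed subset $\{\nu\le m\}$ of $\pi^{-1}(\W_r)$ is therefore also open.
\end{proof}

\section{Limits of Characteristic Series}

From now on put
$$a=p+1,\qquad b=(p+1)/p,\qquad \eta=1/(20p).$$
Let $m$ be a positive integer with $R=v(m)\ge4$. For $l\in\KK$, let
$$\mu_l=\min(tm-d_l,\ pd_l-tm),\qquad \eps_l=\begin{cases}1,&l+1\ge2m,\\-1,&l+1<2m.\end{cases}$$
As a function of $l+1$, the number $\mu_l$ vanishes at $bm$ and $am$, and has its peak $(p-1)hm$ at $2m$. Let $\KK_m=\{l\in\KK: bm\le l+1<am\}$.

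For $2\le r<R$, the elements of $\KK$ in a disk of depth $r$ form a progression with difference $(p-1)p^r$, and $bm$, $2m$, $am$ are congruent modulo this difference. The sums of $\mu_l$ and of $\eps_l$ over the elements of $\KK_m$ in the disk are therefore exactly $(p-1)p^{-r-1}tm^2/2$ and $(p-1)p^{-r-1}m$. Now $(p-1)p^{-r-1}$ is the increase in $g$ from depth $r-1$ to depth $r$. So we may choose the powers of $p$ in
$$A_m=p^{*}\prod_{l\in\KK_m}(k-l)^{\mu_l},\qquad \Lambda_m=p^{*}\prod_{l\in\KK_m}(k-l)^{\eps_l}$$
in such a way that, at the Gauss points of all these disks,
\begin{equation}\label{eq:normal}
v(A_m)=g\,tm^2/2,\qquad v(\Lambda_m)=gm.
\end{equation}

For $\xi\in\ZZ_{R-2}$, write $v_\xi(l)=v((k-l)(\xi))$ and $Q_m(\xi)=\max_{l\in\KK_m}v_\xi(l)\ge2$. If this is finite, then
\begin{equation}\label{eq:Lambda}
v(\Lambda_m(\xi))=mg(\xi)+O(Q_m(\xi)),
\end{equation}
with an absolute constant. Indeed, as we descend from depth $R-2$ to $\xi$, the count above is in error by at most $2$. So $v(\Lambda_m)-mg$ has derivative at most $2$ in absolute value. Beyond depth $Q_m(\xi)$, the term $v(\Lambda_m)$ is constant and the derivative of $mg$ decays geometrically.

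\begin{df}
Let $M\ge1$ and $\xi\in\ZZ_{R-2}$. The pair $(m,\xi)$ is \emph{$M$-regular} if
\begin{align}
v(i)&\le R+M+\eta|i-m|&&\text{for all integers }i\ge1,\label{eq:rega}\\
v_\xi(l)&\le R+M+\eta|l-2m|&&\text{for all }l\in\KK_m.\label{eq:regb}
\end{align}
Here $|i-m|$ and $|l-2m|$ are real absolute values.
\end{df}

Let $\Arc$ be the segment joining $\xi$ to the Gauss point of the disk of depth $R-2$ which contains it. If $\xi$ satisfies~\eqref{eq:regb}, so does every point of $\Arc$. The rest of this section proves the following statement.

\begin{lemma}\label{lemma:barrier}
Fix $M$, and let $R$ be sufficiently large. If $v(m)=R$ and $(m,\xi)$ is $M$-regular, then there is a continuous function $\sigma:\Arc\to\mathbf R$ which is nowhere a slope of $F$ and satisfies $|\sigma-mg|\le R\,Q_m(\xi)$.
\end{lemma}

Suppose that there is a counterexample $(m,\xi)$ for each of infinitely many $R$. We pass to subsequences freely, and implied constants will not depend on $R$. Choose $k_0\in\KK$ in the same disk of depth $R-2$ as $\xi$, and put
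$$X=(k-k_0)/m.$$
For an integer $C\ge2$, let $B_C$ be the disk $|X|\le p^C$ and let $\xi_C$ be its Gauss point. For large $R$ this is a disk of depth $R-C$. There are two cases.

\medskip
\emph{The resonant case.} There are integers $k_1$ and $C_0\ge2$ such that $k_1+2m\in\KK\cap B_{C_0}$ for infinitely many $R$. Restrict to these $R$ and replace $k_0$ by $k_1$, which does not change $B_{C_0}$. The three points $X=b,2,a$ now lie in $\KK$. Put $d=h(k_0+1)$ and $D=(p-1)d/2$. The values of $\mu_l$ at the three points are $pd$, $(p-1)hm+\min(-d,pd)$ and $-d$. Define
$$(A,\Lambda)=\begin{cases}
\Big(A_m\dfrac{(X-2)^{(p+1)d/2}}{(X-b)^{pd}},\ \Lambda_m\dfrac{X-b}{X-2}\Big),&d\ge0,\\[2ex]
\Big(A_m\dfrac{(X-a)^{d}}{(X-2)^{(p+1)d/2}},\ \Lambda_m\dfrac{X-2}{X-a}\Big),&d<0.
\end{cases}$$
Then $\Lambda$ is a unit at all three points, and $A$ is a unit at $a$ and $b$. At $X=2$, that is, at $l=k_0+2m$, the order of $A$ is $(p-1)d_l/2$.

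\medskip
\emph{The non-resonant case.} There are no such integers. Put $C_0=2$, $D=0$ and $(A,\Lambda)=(A_m,\Lambda_m)$.

\medskip
In both cases $\Arc\subset B_{C_0}$, and~\eqref{eq:normal} gives
\begin{equation}\label{eq:outer}
v(A(\xi_C))=g(\xi_C)\,tm^2/2+DC,\qquad v(\Lambda(\xi_C))=g(\xi_C)\,m.
\end{equation}
For fixed $C$, the real distance from $2m$ to $\KK\cap B_C$ tends to infinity with $R$, provided that we omit the point $X=2$ in the resonant case.

Let $S_0$ be the set of indices of degree less than $m$. Given a finite set $\Sigma\subset\e\times\Z$, let $S$ be the symmetric difference of $S_0$ and $\{(e,m+i):(e,i)\in\Sigma\}$. Put
$$s=\#\Sigma,\qquad \|\Sigma\|=\sum_{(e,i)\in\Sigma}|i|,\qquad j=\#\{i\ge0\}-\#\{i<0\}.$$
Then $|j|\le s=O(\sqrt{\|\Sigma\|+1})$. Define
$$f_{R,\Sigma}=\frac{(-1)^{tm+j}\,U_S}{A\Lambda^j},$$
taking this to be zero if some $m+i$ is negative. The rescaled characteristic series is
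$$\Theta_R(X,T)=\frac{F(\kappa,T/\Lambda)}{A\cdot(T/\Lambda)^{tm}}=\sum_\Sigma f_{R,\Sigma}(X)\,T^j .$$

\begin{lemma}\label{lemma:terms}
Fix $C$.
\begin{enumerate}
\item Fix $\Sigma$, and let $R$ be large. In the non-resonant case $f_{R,\Sigma}$ is analytic on $B_C$. In the resonant case its only possible pole in $B_C$ is at $2$, of order $O(s+1)$; it vanishes to order at least $j-d$ at $a$, and at least $pd-j$ at $b$.
\item Let $R$ be large, independently of $\Sigma$. If $\xi'\in B_C$ satisfies~\eqref{eq:regb} with some $M'\ge1$ in place of $M$, then
$$v(f_{R,\Sigma}(\xi'))\ge\tfrac12\|\Sigma\|-O_C(M'(s+1)).$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $l\in\KK$ with $l\ge m+m/(2p)$, let $n_l$ be the number of $(e,i)\in\Sigma$ with $|l-2m|\le2p(|i|+1)$. We claim that
\begin{equation}\label{eq:order}
\mathrm{ord}_{k=l}\,U_S\ge\mu_l+\eps_lj-2n_l .
\end{equation}
For $S=S_0$, the bound in Lemma~\ref{lemma:corank} is $t\min(m,l+1-m)-d_l=\mu_l$. Adding or removing one index changes this bound by at most one, so it suffices to show that it equals $\mu_l+\eps_lj$ when $n_l=0$. If $l\ge2m$, all degrees in $S$ are then less than $l/2$, and the bound is $\mu_l+j$. If $l<2m$, every altered index has degree at most $l$, and its image under $\iota$ is an unaltered index of $S_0$. The bound is then $\mu_l-j$. This proves~\eqref{eq:order}. The first part follows, since for large $R$ we have $n_l=0$ on $\KK\cap B_C$, except at the resonant point $X=2$.

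For the second part let $r=R-C$. If $\mathcal I$ is a finite set of integers in an interval of length $L$, then
\begin{equation}\label{eq:count}
\sum_{l\in\mathcal I}\max(v_{\xi'}(l)-r,0)\le Lp^{-r}+\max_{l\in\mathcal I}\max(v_{\xi'}(l)-r,0),
\end{equation}
because at most $1+Lp^{-\lceil u\rceil}$ of them have $v_{\xi'}(l)\ge u$. The same holds with $v$ in place of $v_{\xi'}$. By~\eqref{eq:rega}, this gives
$$|\beta(m+i)-\beta(m)|\le(p^{-r}+\eta)|i|+C+M.$$
Compare both sums in Lemma~\ref{lemma:hodge} with the sums over $S_0$. Since $\beta$ is non-decreasing, we get
$$v(U_S(\xi_C))\ge g(\xi_C)(tm^2/2+mj)+\sum_{(e,i)\in\Sigma}\big(|i|-|\beta(m+i)-\beta(m)|\big).$$
Thus, by~\eqref{eq:outer},
$$v(f_{R,\Sigma}(\xi_C))\ge(1-p^{-r}-\eta)\|\Sigma\|-O_C(s+1).$$

In passing from $\xi_C$ to $\xi'$, the valuation drops by at most $v_{\xi'}(l)-r$ for each pole $l\in B_C$, counted with multiplicity. The resonant pole costs $O_C(M'(s+1))$. By~\eqref{eq:order}, every other pole lies in $\KK_m$ and has order at most $2n_l$. Apply~\eqref{eq:count} and~\eqref{eq:regb} to the interval $|l-2m|\le2p(|i|+1)$, for each $(e,i)\in\Sigma$. These poles then cost at most
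$$2\sum_{(e,i)\in\Sigma}\big((4p^{1-r}+2p\eta)(|i|+1)+C+M'\big).$$
As $(4p+1)\eta<1/4$ and $r$ is large, the result follows.
\end{proof}

\begin{lemma}\label{lemma:limit}
Along a subsequence, the $\Theta_R$ converge to a nonzero series $\Theta=\sum_{j\in\Z}\theta_j(X)T^j$ with the following properties.
\begin{enumerate}
\item $\Theta$ is analytic on $\mathbf A^1\times\Gm$, with $X=2$ removed in the resonant case.
\item Let $T$ range over a closed annulus. Then $\Theta_R-\Theta\to0$ uniformly over the points of $B_{C_0}$ satisfying~\eqref{eq:regb}, and $|\Theta|=O(|X|^D)$ as $X\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\Sigma$. After multiplication by a fixed power of $X-2$ in the resonant case, the $f_{R,\Sigma}$ are eventually analytic and bounded on each $B_C$. They are defined over a fixed finite extension of $\Q_p$, so boundedness on $B_{C+1}$ gives a subsequence converging on $B_C$. By a diagonal argument, we obtain limits $f_\Sigma$ for all $\Sigma$ and $C$ at once.

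These limits inherit the orders of zeros and poles in Lemma~\ref{lemma:terms}, and its bound at each $\xi_C$. That bound tends to infinity with $\|\Sigma\|$, even after subtracting any multiple of $s$. Hence $\Theta=\sum f_\Sigma T^j$ is analytic where claimed. In the resonant case~\eqref{eq:regb} keeps $X$ away from $2$, so the same lemma gives the uniform convergence.

The coefficient of $T^j$ in $\Theta_R$ is $c_{tm+j}/(A\Lambda^j)$. By Lemma~\ref{lemma:hodge}, \eqref{eq:H} and~\eqref{eq:outer}, we have $v(\theta_j(\xi_C))\ge H_2(|j|)-DC$ for all $C$. This gives the growth estimate. Finally $\xi_2\in\W_{R-1}$, so Lemma~\ref{lemma:touch} shows that $v(\theta_j(\xi_2))=-2D$ for some $|j|\le t$. Thus $\Theta\ne0$.
\end{proof}

In the non-resonant case, Liouville's theorem now shows that $\Theta$ is independent of $X$. The next two lemmas treat the resonant case, and it is here that the $p$-new forms are used.

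\begin{lemma}\label{lemma:new}
Along a further subsequence, there is $\tau\in\C_p^\times$ with the following property. If $T(X)$ is analytic near $X=2$ and $T(2)=\pm\tau$, then $\Theta(X,T(X))$ extends analytically across $X=2$.
\end{lemma}

\begin{proof}
Let $l_0=k_0+2m$ and $\tau_R=\Lambda(2)p^{-l_0/2}$. For $n\ge R-1$, the disk of depth $n$ about $l_0$ contains $\lceil m/p^n\rceil-1$ zeros and $\lceil m/p^{n+1}\rceil-1$ poles of $\Lambda$. The sum of the differences telescopes, and~\eqref{eq:outer} at $\xi_2$ gives $v(\Lambda(2))=m-1$. So the $\tau_R\in\Q_p(\sqrt p)$ have constant valuation, and we may assume that they converge to some $\tau\ne0$.

Put $T_R=(\tau_R/\tau)T$. By the second part of Lemma~\ref{lemma:corank}, $F(\kappa,T_R/\Lambda)$ vanishes at $X=2$ to at least the order of $A$. Hence
$$\Theta_R(X,T_R(X))=\sum_\Sigma f_{R,\Sigma}(X)\,T_R(X)^j$$
has no pole at $2$. In other words, for each $n>0$ the coefficients of $(X-2)^{-n}$ in the terms add up to zero.

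It remains to pass to the limit in this sum. By~\eqref{eq:order}, any pole $l\ne l_0$ of $f_{R,\Sigma}$ in $B_2$ has real distance $O(\|\Sigma\|+1)$ from $l_0$. So for some $M'=O(\log(\|\Sigma\|+2))$, independent of $R$ and at least $1$, the disk $v(X-2)\ge M'$ contains no such pole, and $T$ is an analytic unit on it. The Gauss point of this disk satisfies~\eqref{eq:regb} with $M'$ in place of $M$. By Lemma~\ref{lemma:terms}, the coefficient of $(X-2)^{-n}$ in the term indexed by $\Sigma$ has valuation at least
$$\tfrac12\|\Sigma\|-O\big((s+1)\log(\|\Sigma\|+2)\big).$$
This tends to infinity with $\|\Sigma\|$, uniformly in $R$. We may therefore take the limit term by term, and $\Theta(X,T(X))$ has no negative Laurent coefficients at $2$.
\end{proof}

Now put
$$Y=\frac{(X-a)T+p\tau^2(X-b)/T}{X-2},\qquad T^*=\frac{p\tau^2(X-b)}{(X-a)T}.$$
For given $X$ and $Y$, the first equation is a quadratic with roots $T$ and $T^*$. At $X=2$ these roots are $\pm\tau$, whatever the value of $Y$.

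\begin{lemma}\label{lemma:conic}
There is a nonzero entire function $\Phi$ such that $\Phi(Y)$ vanishes at every zero of $\Theta$.
\end{lemma}

\begin{proof}
Let $\Theta^*(X,T)=(X-a)^d(X-b)^{-pd}\,\Theta(X,T^*)$. Its coefficient of $T^{-j}$ is
$$(p\tau^2)^j\,\theta_j(X)\,(X-a)^{d-j}(X-b)^{j-pd},$$
which has no pole at $a$ or $b$ by Lemma~\ref{lemma:terms}. By the maximum principle on small disks about $a$ and $b$, the series $\Theta^*$ is analytic on all of $(\mathbf A^1\smallsetminus\{2\})\times\Gm$. The product $\Theta\Theta^*$ is nonzero, and it is invariant under $T\mapsto T^*$.

Fix a value of $Y$ in $\C_p^\times$. By invariance, $\Theta\Theta^*$ becomes an analytic function of $X$ alone, for $X\ne a,b,2$. It extends across $a$ and $b$, since at each of them one root of the quadratic remains finite and nonzero. It extends across $2$ by Lemma~\ref{lemma:new}, applied to both roots. As $X\to\infty$, the roots approach those of $T^2-YT+p\tau^2$, so by Lemma~\ref{lemma:limit} the function is $O(|X|^{2D+d-pd})=O(1)$. It is therefore constant.

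Thus $\Theta\Theta^*=\Phi(Y)$, where $\Phi$ is the entire function obtained by putting $X=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:barrier}]
We first find a compact set $\mathcal B\subset B_{C_0}$ containing $\Arc$, and a continuous function $\rho:\mathcal B\to\mathbf R_{>0}$, both independent of $R$, such that $\Theta$ has no zero over $\mathcal B$ with $|T|=\rho$. In the non-resonant case, take $\mathcal B=B_{C_0}$ and a suitable constant $\rho$.

In the resonant case, \eqref{eq:regb} gives $|X-2|\ge\delta$ on $\Arc$ for a fixed $\delta>0$. Since $v(a-b)=-1$, one of the inequalities $|X-a|\ge1$ and $|X-b|\ge1$ holds at $\xi$, and hence on $\Arc$. We may assume that it is the same one for all $R$. Let $\mathcal B\subset B_{C_0}$ be defined by this inequality and $|X-2|\ge\delta$. Choose a large number $\rho_0$ which is not the absolute value of a zero of $\Phi$, and take, respectively,
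$$\rho=\rho_0\frac{|X-2|}{|X-a|}\qquad\text{or}\qquad\rho=\frac{|p\tau^2(X-b)|}{\rho_0\,|X-2|}.$$
When $|T|=\rho$, one term in the numerator of $Y$ dominates and $|Y|=\rho_0$. So $\Theta\ne0$ there, by Lemma~\ref{lemma:conic}.

By compactness, $|\Theta|$ is bounded below on this set. Lemma~\ref{lemma:limit} then shows that, for large $R$, the series $\Theta_R$ has no zero over $\Arc$ with $|T|=\rho$. Thus $\sigma=v(\Lambda)+\log_p\rho$ is nowhere a slope of $F$ on $\Arc$. The factors by which $\Lambda$ and $\Lambda_m$ differ vanish at points of $\KK_m$, so~\eqref{eq:Lambda} gives $\sigma-mg=O(Q_m(\xi))$. For large $R$, the pair $(m,\xi)$ is therefore not a counterexample.
\end{proof}

\section{Arcs of Eigenforms}\label{section:arcs}

We must still show that there are enough regular pairs.

\begin{lemma}\label{lemma:regular}
There is an integer $M$, depending only on $p$, and for each $R\ge4$ a number $L_0$, with the following property. Let $\xi\in\ZZ_{R-2}$ and $Q\ge1$, and let $J\subset[1,\infty)$ be an interval of length $L_0Q$. Suppose that $\log_p(2m)\le Q$ and $Q_m(\xi)\le Q$ for all $m\in J$ with $v(m)=R$. Then $(m,\xi)$ is $M$-regular for one such $m$.
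\end{lemma}

\begin{proof}
Put $L=L_0Q$, with $L_0$ large. There are at least $L/(2p^{R+1})$ candidates $m\in J$ with $v(m)=R$. Suppose that one of them violates~\eqref{eq:regb} at $l$, and put $n=M+\lfloor\eta|l-2m|\rfloor$. Then
$$R+n<v_\xi(l)\le Q,\qquad |l-2m|<n/\eta.$$
In particular, all such $l$ lie in one interval of length $3L$. For a given $n$ they lie in one class modulo $p^{R+n}$, and each excludes at most $2n/\eta$ candidates. So the $n$ with $p^{R+n}\le3L$ exclude at most
$$\sum_{n\ge M}\frac{12Ln}{\eta\,p^{R+n}}\le\frac{L}{10p^{R+1}}$$
candidates, if $M$ is large in terms of $p$. The remaining $n$ involve at most one $l$ altogether, and it excludes at most $2Q/\eta\le L/(10p^{R+1})$ candidates.

For large $M$, a violation of~\eqref{eq:rega} has $i\le2m$, and hence $v(i)\le Q$. The same count then applies to~\eqref{eq:rega}. Since $4/10<1/2$, some candidate survives.
\end{proof}

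\begin{proof}[Proof of Theorem~\ref{theorem:bound}]
There are finitely many components of $\W$, so we work in one. Fix $M$ as in Lemma~\ref{lemma:regular}, then $R$ as in Lemma~\ref{lemma:barrier}, and then $L_0$.

Suppose first that the arc is monotone for the order on the Berkovich disk, with lowest point $\xi$. Let $x$ and $y$ be the ends of the lift, in either order. By Corollary~\ref{cor:outside}, $\nu$ varies by at most $p^R$ over the part of the arc in $\W_{R-1}$. So we may assume that $\xi\in\ZZ_{R-2}$ and that the arc lies in $\Arc$.

Let $n=\max(\nu(x),n_0)$, with $n_0$ a large constant. Suppose that $v(m)=R$, that $(m,\xi)$ is $M$-regular, and that
$$Q_m(\xi)\le Q,\qquad m>n+2RQ.$$
As $g\ge1/2$ on $\Arc$, the function $\sigma$ of Lemma~\ref{lemma:barrier} satisfies $|\sigma/g-m|\le2RQ$. In particular $\sigma>0$. By Lemma~\ref{lemma:slopes}, the continuous function $v(\lambda)-\sigma\circ\pi$ does not vanish on the lift. It is negative at $x$, and hence at $y$. Therefore
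\begin{equation}\label{eq:final}
\nu(y)<m+2RQ.
\end{equation}

To choose $m$, let $Q=\log_p(p^3n)$ and put
$$n_1=n+3RQ,\qquad n_2=p(n_1+L_0Q),\qquad J_i=[n_i,\,n_i+L_0Q].$$
For $m\in J_1\cup J_2$ we have $2m<p^3n$ and $\KK_m\subset[n,p^3n)$. At most one integer $l$ in this range has $v_\xi(l)>Q$. If $m\in J_1$ and $m'\in J_2$, then $am\le bm'$, so $\KK_m$ and $\KK_{m'}$ are disjoint. Thus Lemma~\ref{lemma:regular} applies to at least one of $J_1$ and $J_2$, and~\eqref{eq:final} gives
$$\nu(y)\le pn+O(\log n).$$
If $\xi$ is non-Liouville, we may instead take $Q$ to be a large multiple of $\log n$, with this multiple and $n_0$ depending on $\xi$. Then there is no exceptional $l$, we can use $J_1$, and $\nu(y)\le n+O(\log n)$.

A general arc is the union of at most two monotone arcs, whose lowest points are among its ends. Applying the estimates to each gives the first part of the theorem, and the upper bound in the second. The lower bound follows by exchanging $x$ and $y$.
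\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Apply the first part of Theorem~\ref{theorem:bound} to each restriction $f|_{[0,u]}$. Since $g\le1$, the slope is bounded on $f([0,1))$. As $(\pi,\lambda)$ is finite, $f([0,1))$ has compact closure. The intersection of the closures of the sets $f([u,1))$ is then non-empty and connected. It lies in the discrete fibre over $\gamma(1)$, so it is a single point, and $f$ converges to that point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:onto}]
Locally on the source and target, $Y\to\Omega$ is a finite map from a curve to a smooth curve. Every branch at $\pi(x)$ is therefore the image of a branch at $x$, and arcs lift for a short time. Since $Y$ is closed in $\pi^{-1}(\Omega)$, Theorem~\ref{theorem:main} shows that a maximal lift is defined on all of $[0,1]$. Finally, $\Omega$ is arcwise connected.
\end{proof}

Theorem~\ref{theorem:main} contains the results of~\cite{Cal} and~\cite{DL}. Suppose that we are given a map from the punctured disk to $\E$ whose weight extends across the puncture. If the weight is constant, so is the map. Otherwise the Gauss points of the disks about the origin give a lift of a half-open arc in $\W$. By the theorem, $\lambda^{-1}$ is bounded on these points, and hence on the punctured disk. So $\lambda$ extends to a unit, and the map itself extends because $(\pi,\lambda)$ is finite.

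\medskip

It remains to show that the logarithm in Theorem~\ref{theorem:bound} is needed. Let $p=2$ and $N=1$, and fix an even weight $\kappa$ with $0<v(w(\kappa))<3$. By Buzzard and Kilford~\cite{BK}, the slopes at $\kappa$ are all the non-negative integer multiples of $v(w(\kappa))=4g(\kappa)$. So $\nu$ takes every value in $4\Z_{\ge0}$ over $\kappa$. By Buzzard and Calegari~\cite{BCslopes}, the cuspidal slopes in weight $0$ are
$$s_n=1+2v\big((3n)!/n!\big)=4n+O(\log (n+1)),\qquad n\ge1.$$
We have $s_n-s_{n-1}=2v((3n-1)(3n-2))$, which equals $4j$ when $3n-2=4^j$. Choose $x$ over $\kappa$ with $\nu(x)$ within $2$ of the midpoint of this gap. By Corollary~\ref{cor:onto}, the arc from $\kappa$ to weight $0$ has a lift starting at $x$. Its other end $y$ satisfies
$$|\nu(y)-\nu(x)|\ge2j-2=\log_2\nu(x)-O(1).$$

\end{document}
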